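\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amssymb,bm}
\usepackage[hidelinks]{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\wt}{\widetilde}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\conj}{\operatorname{conj}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}

\begin{document}

\title[Stacking disorder and the D twin]{Stacking disorder without
non-degeneracy,\\ and the twin of Schwarz' D surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

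\begin{abstract}
Chen and Traizet proved that a balanced, non-degenerate configuration of
nodes in a flat torus $T$ can be opened into a family of embedded minimal
surfaces in $T\times\R$, close to the horizontal foliation. We show that every
balanced configuration can be opened, whether degenerate or not. On the
hexagonal torus we also leave the neighborhood of the foliation. For every
stacking sequence of the close packing, we construct a family that extends up
to the largest flux attained in the rPD family. This range contains the flux
of Schwarz' D surface. As a consequence, we prove the existence of the D twin,
which has been observed in experiments and computed numerically.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Materials modeled on triply periodic minimal surfaces (TPMSs) have defects,
as ordinary crystals do. Han, Xiong, Bai and Che~\cite{han2011} found
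mesoporous silica in which two mirror images of Schwarz' D surface meet along
a plane; see also~\cite{han2020}. Chen~\cite{chen} asked whether a minimal
surface with this structure exists, and gave numerical evidence that it does.

Chen and Traizet~\cite{CT} gave the first rigorous construction of such
defects. Building on the node-opening technique of~\cite{traizet2008,MT},
they joined infinitely many horizontal tori by small catenoid necks, and
obtained uncountably many families of non-periodic minimal surfaces. Among
them are twins of the rPD surfaces, the rhombohedral deformations of D, near
their catenoid limit.

Their theorem has two limitations, both due to the Implicit Function Theorem.
First, the limit positions of the necks must be not only balanced but also
non-degenerate. They noticed that certain degenerate configurations of period
two are nevertheless limits of TPMSs, and left open how general this
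is~\cite[Remark~2.2]{CT}. Second, the necks must be smaller than an
unspecified constant. So the theorem does not reach the D surface, whose twin
is the one seen in the laboratory. To our knowledge, neither limitation has
been lifted since.

\medskip

In this paper we remove the first limitation for all tori and all
configurations. We remove the second for the close-packed configurations,
which include the twins and stacking faults of the rPD and H surfaces.

\subsection{Mathematical setting}

We follow the terminology of~\cite{CT}. Let $T=\C/\Lambda$, where
$\Lambda=\Z+\tau\Z$ and $\Im\tau>0$. A minimal surface $M\subset T\times\R$ is
\emph{stacked} if, for some increasing sequence of heights $(h_k)_{k\in\Z}$,
\begin{itemize}
\item the section of $M$ at height $h_k$ is one smooth simple closed curve,
null-homotopic in $T$;
\item the part of $M$ between the heights $h_k$ and $h_{k+1}$ is a torus minus
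two disks.
\end{itemize}
The $k$-th \emph{neck} is an annulus around the section at height $h_k$. The
\emph{vertical flux} of $M$ is the integral of the vertical component of the
upward conormal along any such section.

Let $(p_k)_{k\in\Z}$ be points of $T$ with $p_0=0$ and $p_k\ne p_{k-1}$. The
sequence $\bm q$ of differences $q_k=p_k-p_{k-1}$ is called a
\emph{configuration}. We say that a family $(M_t)$ of stacked minimal surfaces
\emph{opens} $\bm q$ if it has the limit behavior obtained in~\cite{CT}: as
$t\to0$, it converges to the foliation by horizontal tori, and the $k$-th neck
becomes a catenoid after rescaling while its position in $T$ tends to $p_k$.

\subsection{Definitions and main results}

Let $\zeta$ be the Weierstrass zeta function of $\Lambda$. The \emph{Hecke
form} is the $\Lambda$-periodic function
\begin{equation}\label{eq:hecke}
G(q)=\zeta(q)+aq+b\bar q,\qquad b=-\frac{\pi}{\Im\tau},\quad a=-b-2\zeta(1/2).
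\end{equation}

\begin{definition}[\cite{CT}]
A configuration is \emph{balanced} if $G(q_k)$ does not depend on $k$. It is
\emph{uniformly separated} if the $q_k$ stay away from $0$. It is
\emph{non-degenerate} if the differential of $(q_k)\mapsto(G(q_k))$ is an
automorphism of $\ell^\infty$.
\end{definition}

The main theorem of~\cite{CT} opens the configurations that have all three
properties. We need only the first.

\begin{theorem}\label{thm:degenerate}
Let $T$ be any flat torus and $\bm q$ any balanced configuration. Then there
is a smooth family $(M_t)_{0<t<t_0}$ of embedded stacked minimal surfaces in
$T\times\R$ that opens $\bm q$. If $\bm q$ is periodic, each $M_t$ is a TPMS.
\end{theorem}

Uniform separation follows from balance, because $G$ has finite
fibers~\cite[Theorem~2.2]{CT}. What is new is the removal of non-degeneracy.

\medskip

Now let $\tau=e^{\ii\pi/3}$, and let $\Delta$ be the closed equilateral
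triangle with vertices $0$ and $e^{\pm\ii\pi/6}/\sqrt3$. It has height $1/2$,
and six mirror images of it tile $T$.

\begin{definition}
A configuration is \emph{close-packed} if $q_k=\varepsilon_k(1+\tau)/3$ with
$\varepsilon_k=\pm1$. Equivalently, each $p_k$ is a vertex of $\Delta$.
\end{definition}

The rPD surface with parameter $r>0$ has Gauss map $g$ and height differential
\begin{equation}\label{eq:rPD}
dh=c\,\frac{g\,dg}{\sqrt{g(g^3-r^3)(g^3+r^{-3})}},\qquad c>0.
\end{equation}
It is Schwarz' D surface for $r=1/\sqrt2$ and Schwarz' P surface for
$r=\sqrt2$; see~\cite[\S3.1]{chen}. We scale and place it so that its vertical
mirror planes cut out the prism $\Delta\times\R$. We will show that its
vertical flux then has a unique maximum. This maximum is denoted by
$2\pi t_*$, and it is attained at a parameter
\[
r_*\in(1/\sqrt2,\sqrt2).
\]
Numerically $t_*\approx0.306$ and $r_*\approx1.27$, while the D surface has
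flux $2\pi t$ with $t\approx0.249$. These three approximations are not used in
the proofs.

\begin{theorem}\label{thm:global}
For every close-packed configuration $\bm q$ there is a family
$(M_t)_{0<t\le t_*}$ of properly embedded stacked minimal surfaces in
$T\times\R$ that opens $\bm q$. The surface $M_t$ has vertical flux $2\pi t$
and is symmetric in the faces of $\Delta\times\R$, and its $k$-th neck is
centered on $\{p_k\}\times\R$. Its Weierstrass data are real analytic in
$t\in(0,t_*)$. If all $\varepsilon_k=1$, the $M_t$ are the rPD surfaces with
$0<r\le r_*$.
\end{theorem}

By the last statement, $t_*$ is the best bound common to all these families;
see also Remark~\ref{rem:sharp}.

We call two surfaces \emph{asymptotic} as $x_3\to+\infty$ if there is a
homeomorphism between their upper ends that moves points and unit normals by
amounts tending to zero.

\begin{theorem}\label{thm:asymptotic}
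Let $0<t<t_*$, and let $M_t$, $M_t'$ be the surfaces given by
Theorem~\ref{thm:global} for $\bm q$, $\bm q'$. Then $M_t$ is a TPMS if and
only if $\bm q$ is periodic. If $q_k'=q_k$ for all large $k$, then $M_t'$ is
asymptotic to a translate of $M_t$ as $x_3\to+\infty$. The analogous statement
holds as $x_3\to-\infty$.
\end{theorem}

\begin{corollary}\label{cor:twin}
Every rPD surface with $r<r_*$, and in particular Schwarz' D surface, has a
twin. That is, there is a properly embedded minimal surface in $T\times\R$,
not triply periodic, which has a horizontal mirror plane and is asymptotic to
the given surface as $x_3\to+\infty$ and to its mirror image as
$x_3\to-\infty$.
\end{corollary}

The P surface lies beyond $r_*$, and we do not know whether it has a twin.

\medskip

Section~\ref{sec:examples} gives examples. The three theorems are proved in
Sections~\ref{sec:degenerate}, \ref{sec:global} and~\ref{sec:asymptotic}, in
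this order. Their technical ingredients come last: Section~\ref{sec:hecke}
treats the degenerate points of the Hecke form, and Section~\ref{sec:period}
estimates the period function of Section~\ref{sec:global}.

\section{Examples}\label{sec:examples}

\subsection{Degenerate configurations}

A point $q\in T\setminus\{0\}$ is \emph{degenerate} if $dG(q)$ is singular,
that is, if $|\wp(q)-a|=|b|$. A configuration that contains such a point is
not covered by the theorem of~\cite{CT}.

\begin{example}
On every torus the degenerate points form a curve. Since $G$ has finite
fibers, it is not constant on any arc, so all but finitely many points of this
curve are folds of $G$. Let $\wt q$ be a fold. The local degree of $G$ at
$\wt q$ is $0$, whereas $G\colon T\to\C\cup\{\infty\}$ has degree $1$. Hence
$G(\wt q')=G(\wt q)$ for some $\wt q'\ne\wt q$, and Theorem~\ref{thm:degenerate}
opens every sequence in $\{\wt q,\wt q'\}$. So it yields uncountably many new
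limit configurations on every torus. As the local degree vanishes, they are
not obtained by simply replacing the Implicit Function Theorem with degree
theory.
\end{example}

\begin{example}
The three half periods are zeros of $G$. For special $\tau$ one of them is
degenerate, for instance on the rhombic torus of~\cite[Remark~2.2]{CT}. By
Theorem~\ref{thm:degenerate}, every sequence of half periods can be opened,
for every $\tau$.
\end{example}

\subsection{The D surface with defects}

Here we take the value of $t$ that corresponds to the D surface.

\begin{example}
If $\varepsilon_k$ changes sign exactly once, we obtain the D twin. If
$\varepsilon_k=1$ with finitely many exceptions, we obtain stacking faults:
the two ends are asymptotic to translates of the same D surface.
\end{example}

\begin{example}
Alternating signs give one of Schwarz' H surfaces. If $\varepsilon_k$
alternates for $k<0$ and equals $1$ for $k\ge0$, we obtain an interface
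between that H surface and the D surface.
\end{example}

\begin{example}
If the sign changes after every $n$ steps, we obtain a TPMS with horizontal
mirror planes $n$ layers apart. These are the polysynthetic twins
of~\cite{chen}. They exist for all $n$ with the flux of the D surface.
\end{example}

\subsection{Historical remarks}

The zeros of $G$ were counted by Lin and Wang~\cite{LW}. Bergweiler and
Eremenko~\cite{BE} gave a second proof by viewing them as fixed points of an
anti-meromorphic map, a method that goes back to Khavinson and
\'Swi\c{a}tek~\cite{KS}. Chen and Traizet extended this to the equation $G=C$.
For $C=0$, the parabolic fixed points were studied in~\cite{BMMS}. Our
Lemma~\ref{lem:two} is the classical argument of Fatou used in these works.
What we add is Lemma~\ref{lem:half}, and the observation that the two lemmas
together unfold all degenerate solutions at once.

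The Weierstrass data of Section~\ref{sec:global} are a non-periodic version of
the Schwarz--Christoffel data that Fujimori and Weber~\cite{FW} introduced for
TPMSs with vertical mirror planes. Chen~\cite[\S3.2]{chen} wrote down such
data for polysynthetic twins. As explained there, the period problem was
solved for $n\le2$ by symmetry, and for every $n$ near the catenoid limit
by~\cite{traizet2008}. We solve it for all stacking sequences by a comparison
with the rPD surface of the same flux.

\section{Construction from balanced configurations}\label{sec:degenerate}

\subsection{Opening nodes}

Non-degeneracy enters the construction of~\cite{CT} only in the last
application of the Implicit Function Theorem. We state what is proved there
before that step. We lift the $q_k$ to a bounded sequence in $\C$.

\begin{proposition}[{\cite[\S\S3.1--3.6]{CT}}]\label{prop:CT}
Let $\bm q$ be uniformly separated. For $(t,\bm u)$ in a neighborhood of
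$(0,\bm q)$ in $\R\times\ell^\infty$, there are Weierstrass data whose
parameters depend smoothly on $(t,\bm u)$, and a smooth map
$\Psi(t,\bm u)\in\ell^\infty$, such that:
\begin{itemize}
\item[(a)] $\Psi_k(0,\bm u)=G(u_k)$ for all $k$;
\item[(b)] if $t\ne0$ and $\Psi_k(t,\bm u)$ does not depend on $k$, then the
data define a minimal immersion into $T\times\R$.
\end{itemize}
If $\bm q$ has an even period, the construction commutes with the
corresponding shift.
\end{proposition}

In the notation of~\cite{CT}, $\Psi_k=\mathcal G_k/(-2\pi\ii)$; see
Propositions~3.3--3.5 and the proof of Proposition~3.6 there.

\subsection{Balancing}

In~\cite{CT} the common value of the $\Psi_k$ is kept fixed. We let it move
with $t$, along a path given by the following result, which is proved in
Section~\ref{sec:hecke}.

\begin{proposition}\label{prop:unfold}
For $C_0\in\C$, the equation $G=C_0$ has finitely many solutions
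$\wt q_1,\dots,\wt q_n$ in $T$. There are real analytic paths $C(s)$ and
$\wt q_i(s)$, $0\le s<s_0$, starting at $C_0$ and $\wt q_i$, such that
$G(\wt q_i(s))=C(s)$, and no $\wt q_i(s)$ is degenerate for $s>0$.
\end{proposition}

Let $\bm q$ be balanced and $C_0=G(q_0)$. Then $\bm q$ takes finitely many
values, so Proposition~\ref{prop:CT} applies. Put $q_k(s)=\wt q_i(s)$ whenever
$q_k=\wt q_i$, and $A_s=d_{\bm u}\Psi(0,\bm q(s))$. The finitely many functions
$\det dG(\wt q_i(s))$ are analytic at $s=0$ and not identically zero. So there
are $K>0$ and an integer $N\ge0$ with
\[
\|A_s^{-1}\|\le Ks^{-N}\quad\text{for small }s>0.
\]
Let $L$ bound the first and second derivatives of $\Psi$ near $(0,\bm q)$. We
set $t=s^{2N+1}$ and consider the map
\[
\bm u\longmapsto\bm u-A_s^{-1}\big(\Psi(t,\bm u)-C(s)\bm1\big)
\]
on the closed ball with center $\bm q(s)$ and radius $R=2KLs^{N+1}$. It moves
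the center by at most $Ks^{-N}Lt=R/2$. Its derivative has norm at most
$Ks^{-N}L(t+R)=O(s)$, which is less than $1/3$ for small $s$. Hence it has a
unique fixed point $\bm u(t)$, which lies in the interior of the ball. We have
\[
\Psi_k(t,\bm u(t))=C(s)\ \text{ for all }k,\qquad
\lim_{t\to0}\|\bm u(t)-\bm q\|_\infty=0.
\]
The derivative bound shows that $d_{\bm u}\Psi(t,\bm u(t))$ is invertible, so
$\bm u(t)$ is smooth for $t>0$. By Proposition~\ref{prop:CT}(b) we obtain
minimal surfaces $M_t$. If $\bm q$ is periodic, then so is $\bm u(t)$ by
uniqueness, and $M_t$ is a TPMS.

\begin{remark}
Conversely, if solutions as in Proposition~\ref{prop:CT}(b) converge to
$(0,\bm q)$, then $\bm q$ is balanced by (a). So the one remaining hypothesis
is necessary for this construction.
\end{remark}

\subsection{Embeddedness}

It is shown in~\cite[\S3.7]{CT} that the resulting surfaces are embedded and
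stacked for small $t$, and that they open $\bm q$. That argument does not
involve non-degeneracy. Nor does it use differentiability of $\bm u(t)$ at
$t=0$, which may fail here. Its inputs are the following.
\begin{itemize}
\item On each torus minus two disks, the horizontal differential of the
immersion and the form $t^{-1}dh$ converge to their values at $(0,\bm q)$,
uniformly in $k$. So the layers are graphs, with convex level curves near the
necks.
\item The form $t^{-1}dh$ is uniformly bounded on the boundary circles of the
necks. Its Laurent expansion then gives the limit positions of the necks, and
shows that consecutive layers are a distance $\sim-2t\log t$ apart.
\item By Shiffman's theorem, the annuli between the convex level curves are
embedded.
\end{itemize}
The first two hold whenever $(t,\bm u)\to(0,\bm q)$ in $\R\times\ell^\infty$
along solutions, because the data are jointly continuous in $t$ and the
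parameters~\cite[Proposition~3.1]{CT}. So the argument applies to our family,
and Theorem~\ref{thm:degenerate} is proved.

\section{Construction from close-packed configurations}\label{sec:global}

This section does not use node opening. We construct a minimal strip in
$\Delta\times\R$ that meets the faces orthogonally, and then reflect it.

\subsection{Parameters}

Let $o_k$ be the vertex of $\Delta$ other than $p_{k-1}$ and $p_k$. Let
$\nu_k$ be the unit vector pointing from $p_k$ to the center of $\Delta$. The
step from $p_{k-1}$ to $p_k$ is clockwise when $\varepsilon_k=1$, so
$\nu_k=e^{-2\pi\ii\varepsilon_k/3}\nu_{k-1}$. Writing $\conj$ for complex
conjugation, put
\[
s_k=(-1)^k\varepsilon_k,\qquad I_k(X)=\conj^{k+1}\big((X-p_k)/\nu_k\big).
\]
Then $I_k$ is a symmetry of $\Delta$, and
\begin{equation}\label{eq:Ik}
I_k(p_k)=0,\qquad I_k(o_j)=e^{-\ii\pi s_j/6}/\sqrt3\quad\text{for }j=k,k+1.
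\end{equation}

The parameters are $t>0$ and a bounded real sequence $\bm m=(m_k)$ with
$\inf m_k>0$. Define real numbers $x_k$ and $c_k$ by
\[
c_0=0,\qquad c_k=x_k+3m_k=x_{k+1}-3m_{k+1}.
\]
We work on the strip $S=\{z=x+\ii y:0\le y\le\pi\}$, divided into the
rectangles $R_k=\{x_k\le x\le x_{k+1}\}$. Let $z_k=x_k$ if $s_k=1$, and
$z_k=x_k+\ii\pi$ if $s_k=-1$. The rectangle $R_k$ will give one sixth of the
$k$-th neck, and $z_k$ will be mapped to the vertical line through $o_k$.

\subsection{The Gauss map and the height differential}

Using principal branches, define in the interior of $S$
\begin{equation}\label{eq:gk}
g_k(z)=e^{(z-c_k)/3-\ii\pi/6}
\prod_{j\le k}\big(1-s_je^{x_j-z}\big)^{\frac23(-1)^{j-k}}
\prod_{j>k}\big(1-s_je^{z-x_j}\big)^{\frac23(-1)^{j-k}}.
\end{equation}
This function extends holomorphically and without zeros to
$S\setminus\{z_j:j\in\Z\}$. In the product $g_{k-1}g_k$ all factors with
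$j\ne k$ cancel, and
\[
g_{k-1}g_k=e^{2(z-x_k)/3-\ii\pi/3}\,
\frac{(1-s_ke^{x_k-z})^{2/3}}{(1-s_ke^{z-x_k})^{2/3}}=e^{\ii\pi s_k/3}.
\]
The last equality is checked on $x=x_k$, using $\arg(1-e^{-\ii y})=(\pi-y)/2$
and $\arg(1+e^{-\ii y})=-y/2$. Since
$-\nu_k/\nu_{k-1}=e^{\ii\pi\varepsilon_k/3}$, the data
\[
g=(-1)^k\nu_k\,g_k^{(-1)^{k+1}},\qquad dh=\frac t3\,dz
\]
do not depend on $k$. The Weierstrass representation gives a map
\[
f=(X,tx/3)\colon S\to\C\times\R,\qquad
dX=\tfrac12\big(\overline{g^{-1}dh}-g\,dh\big).
\]
It is a minimal immersion away from the $z_k$. It is continuous at $z_k$,
where $|g|^{\pm1}=O(|z-z_k|^{-2/3})$. We normalize it by $X(z_0)=o_0$.

Let $u_k+\ii\theta_k$ be the logarithm of $g_k$ obtained factor by factor
from~\eqref{eq:gk}, and let $Y_k=I_k\circ X$. For both parities of $k$,
\begin{equation}\label{eq:dY}
\partial_xY_k=\frac t3\sinh(u_k)\,e^{\ii\theta_k},\qquad
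\partial_yY_k=\frac{\ii t}3\cosh(u_k)\,e^{\ii\theta_k}.
\end{equation}
We have $\theta_k=-\pi/6$ on the lower side of $R_k$ and $\theta_k=\pi/6$ on
the upper side. So $f$ maps each of these sides into a vertical plane, which
the surface meets orthogonally.

\subsection{The Period Problem}

We say that $R_k$ is \emph{in position} if $Y_k$ maps its lower side into the
line $\R e^{-\ii\pi/6}$ and its upper side into the line $\R e^{\ii\pi/6}$.
The Period Problem asks that every $R_k$ be in position.

To write it as an equation, let $\av{\cdot}$ be the mean over the circle
$|w|=1$, and put
\[
\gamma_\pm=\av{|1-w|^{\pm2/3}},\qquad
\av{F}_\pm=\gamma_\pm^{-1}\av{|1-w|^{\pm2/3}F}.
\]
By~\eqref{eq:moments} below, $\gamma_-=1.4609\ldots$ and
$\gamma_+=1.1320\ldots$. Let $w_n=w$ for $n>0$ and $w_n=\bar w$ for $n<0$. For
a summable real sequence $\xi=(\xi_n)_{n\ne0}$ with $|\xi_n|<1$, define
\[
A=\prod_{n\ne0}\big(1-(-1)^n\xi_nw_n\big)^{-\frac23(-1)^n},\qquad
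\alpha(\xi)=\av{A}_-,\qquad\beta(\xi)=\av{A^{-1}}_+.
\]
These means are real because $A(\bar w)=\overline{A(w)}$. The \emph{period
function} is
\[
\Phi(m,\xi)=\gamma_-e^{m}\alpha(\xi)+\gamma_+e^{-m}\beta(\xi).
\]
Finally, put
\[
P_k(\bm m)=\Phi(m_k,\xi^{(k)}),\qquad
\xi^{(k)}_n=\varepsilon_k\varepsilon_{k+n}\,e^{-|x_{k+n}-x_k|}.
\]

\begin{proposition}\label{prop:period}
Suppose that
\begin{equation}\label{eq:period}
P_k(\bm m)=\frac3{\pi t}\quad\text{for all }k\in\Z.
\end{equation}
Then $R_k$ is in position and $X(z_k)=o_k$ for all $k$.
\end{proposition}

\begin{proof}
Let $z_k^*$ be the other endpoint of the segment $x=x_k$. By~\eqref{eq:Ik}
and~\eqref{eq:dY}, $X$ maps the boundary arc through $z_k^*$ into a line
parallel to $p_{k-1}p_k$. It maps the arcs to the left and to the right of
$z_k$ into lines parallel to $p_{k-1}o_k$ and $p_ko_k$, respectively.

With $w=s_ke^{\ii y}$, formula~\eqref{eq:gk} gives
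\begin{equation}\label{eq:onsegment}
e^{\ii\pi s_k/6}/g_k(x_k+\ii y)=e^{m_k}|1-w|^{-2/3}A(w),\qquad\xi=\xi^{(k)}.
\end{equation}
So by~\eqref{eq:dY}, the component of $X(z_k)-X(z_k^*)$ along the inner normal
of the side $p_{k-1}p_k$ is
\[
\frac t3\int_0^\pi\cosh(u_k)\cos\Big(\theta_k-\frac{\pi s_k}6\Big)dy
=\frac{\pi t}6P_k(\bm m)=\frac12,
\]
which is the height of $\Delta$.

If $X(z_k)=o_k$, it follows that the three lines above contain the sides of
$\Delta$, so $R_{k-1}$ and $R_k$ are both in position. Conversely, suppose
that one of them is in position. Then $X(z_k^*)$ lies on the line
$p_{k-1}p_k$ and $X(z_k)$ lies on the line of another side, which forces
$X(z_k)=o_k$. We conclude by induction in both directions from $k=0$.
\end{proof}

\subsection{Comparison with the rPD surfaces}

For $\mu>0$ we write
\[
\rho=e^{-6\mu},\qquad\xi^\mu=(\rho^{|n|})_{n\ne0},\qquad
Q_\mu=\{\xi:|\xi_n|\le\rho^{|n|}\},\qquad\varphi(\mu)=\Phi(\mu,\xi^\mu).
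\]
If all $m_j\ge\mu$, then $\xi^{(k)}\in Q_\mu$ for all $k$. The next two
propositions are proved in Section~\ref{sec:period}. We write
$\partial_n=\partial/\partial\xi_n$.

\begin{proposition}\label{prop:estimates}
Let $\rho\le1/9$ and $\xi\in Q_\mu$.
\begin{itemize}
\item[(a)] The values $\alpha,\beta$ lie in $[0.8,1.2]$, and all
$\partial_n\alpha,\partial_n\beta$ lie in $(0,0.9]$.
\item[(b)] If $\varphi'(\mu)>0$ and $m\ge\mu$, then
\[
\frac{\partial\Phi}{\partial m}
-\sum_{n\ne0}\big(3\xi_n+(6|n|-3)\rho^{|n|}\big)\partial_n\Phi\ge\varphi'(\mu).
\]
\end{itemize}
\end{proposition}

\begin{proposition}\label{prop:rPD}
For every $\mu>0$, the data $\varepsilon_k=1$, $m_k=\mu$,
$t=3/(\pi\varphi(\mu))$ give an rPD surface. Its parameter $r$ increases from
$0$ to $\infty$ as $\rho$ increases from $0$ to $1$. The function $\varphi$ is
strictly convex and attains its minimum at a point $\mu_*$ with
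\[
1/128<e^{-6\mu_*}<1/9.
\]
The D surface has $\rho\le1/128$, and the P surface has $\rho>1/9$.
\end{proposition}

A horizontal section of the reflected surface consists of six copies of a
segment $x=\text{const}$. So the vertical flux is $6\pi\cdot t/3=2\pi t$.
Proposition~\ref{prop:rPD} thus justifies the definition of $t_*$ and $r_*$ in
the introduction, with $t_*=3/(\pi\varphi(\mu_*))$.

From now on $0<t\le t_*$, and $\mu=\mu(t)\ge\mu_*$ is the solution of
$\varphi(\mu)=3/(\pi t)$. It exists because $\varphi(\mu)\sim\gamma_-e^\mu$ as
$\mu\to\infty$.

\begin{proposition}\label{prop:solve}
For every sequence of signs, equation~\eqref{eq:period} has a solution
$\bm m(t)\in[\mu,\mu+1]^\Z$. If $t<t_*$, it is the only bounded solution with
all $m_k\ge\mu$, and it is a real analytic function of $t$ with values in
$\ell^\infty$.
\end{proposition}

\begin{proof}
Let $\bm m\in[\mu,\mu+1]^\Z$. By Proposition~\ref{prop:estimates}(a), $\Phi$
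increases with each $\xi_n$. Hence
\[
m_k=\mu\quad\Longrightarrow\quad P_k(\bm m)\le\Phi(\mu,\xi^\mu)=\varphi(\mu).
\]
Since $\gamma_+<\gamma_-$ and $e^{2\mu}>2$, we have
$\varphi(\mu)\le1.8\,\gamma_-e^\mu$. Hence
\[
m_k=\mu+1\quad\Longrightarrow\quad
P_k(\bm m)\ge0.8\,\gamma_-e^{\mu+1}>\varphi(\mu).
\]
Consider the map that replaces each $m_k$ by the point of $[\mu,\mu+1]$
nearest to $m_k-P_k(\bm m)+\varphi(\mu)$. It is continuous on the compact
convex set $[\mu,\mu+1]^\Z$ in the product topology, so it has a fixed point
by the Schauder--Tychonoff theorem. By the two implications, a fixed point
solves~\eqref{eq:period}.

Now let $t<t_*$, so that $\varphi'(\mu)>0$. The $P_k$ extend holomorphically,
with a common bound, to a complex $\ell^\infty$-neighborhood of any admissible
$\bm m$. So $P=(P_k)$ is a real analytic map into $\ell^\infty$. The distance
$|x_{k+n}-x_k|$ is a linear form in $\bm m$ with non-negative coefficients.
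The coefficient of $m_k$ is $3$, and the others add up to $6|n|-3$. Therefore,
if all $m_j\ge\mu$, the entries $J_{kj}=\partial P_k/\partial m_j$ of $dP$
satisfy
\[
J_{kk}=\frac{\partial\Phi}{\partial m}-3\sum_n\xi_n\partial_n\Phi,\qquad
\sum_{j\ne k}|J_{kj}|\le\sum_n(6|n|-3)\rho^{|n|}\partial_n\Phi.
\]
Proposition~\ref{prop:estimates} gives
\begin{equation}\label{eq:dominant}
J_{kk}-\sum_{j\ne k}|J_{kj}|\ge\varphi'(\mu),\qquad|J_{kj}|\le C\rho^{|j-k|},
\end{equation}
where $C$ depends only on $\sup m_j$. These inequalities persist when $J$ is
averaged along a segment. So any two bounded sequences with entries at least
$\mu$ satisfy
\[
\|P(\bm m)-P(\bm m')\|_\infty\ge\varphi'(\mu)\|\bm m-\bm m'\|_\infty.
\]
This proves uniqueness. Applied with the smaller of $\mu(t)$ and $\mu(t')$, it
also shows that $\bm m(t)$ is continuous. Finally $dP$ is invertible
by~\eqref{eq:dominant}, so $\bm m(t)$ is real analytic.
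\end{proof}

If all $\varepsilon_k=1$, the constant sequence $m_k=\mu$ is a solution. It is
$\bm m(t)$ for $t<t_*$, and we choose it for $t=t_*$ as well.

\begin{remark}\label{rem:sharp}
For these signs, the solution cannot be continued to $t>t_*$, even through
non-periodic sequences. Indeed, let $\bm m$ be any bounded solution with all
$e^{-6m_k}\le1/9$, and let $\lambda=\sup m_k$. Then
$\xi^{(k)}_n\ge\xi^\lambda_n$, so $3/(\pi t)\ge\Phi(m_k,\xi^\lambda)$ for all
$k$. Letting $m_k$ approach $\lambda$ gives
$3/(\pi t)\ge\varphi(\lambda)\ge\varphi(\mu_*)$, that is, $t\le t_*$.
\end{remark}

\subsection{Embeddedness}

We now take $\bm m=\bm m(t)$.

\begin{lemma}\label{lem:angle}
We have $|\theta_k|<\pi/3$ on $R_k\setminus\{z_k,z_{k+1}\}$.
\end{lemma}

\begin{proof}
The product of $e^{x_k-x}$ and $e^{x-x_{k+1}}$ is at most $1/9$. Suppose that
$e^{x-x_{k+1}}\le1/3$; otherwise exchange the roles of the factors $j=k$ and
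$j=k+1$ in~\eqref{eq:gk}. The exponential and the factor $j=k$ contribute
\[
\frac y3-\frac\pi6+\frac23\arg\big(1-s_ke^{x_k-x}e^{-\ii y}\big)
\]
to $\theta_k$. The argument lies in $[0,(\pi-y)/2]$ if $s_k=1$ and in
$[-y/2,0]$ if $s_k=-1$. So this contribution lies in $[-\pi/6,\pi/6]$.

The other factors have the form $(1-\eta_j)^{\pm2/3}$ with
$\sum|\eta_j|\le\frac13\cdot\frac98+\frac18=\frac12$. Since
$|\arg(1-\eta)|\le\arcsin|\eta|\le\frac\pi3|\eta|$ for $|\eta|\le1/2$, they
contribute at most $\pi/9$ in absolute value.
\end{proof}

\begin{proposition}\label{prop:embedded}
The images of $f(S)$ under the group generated by the reflections in the faces
of $\Delta\times\R$ form a properly embedded stacked minimal surface $M_t$ in
$T\times\R$.
\end{proposition}

\begin{proof}
Fix $x\in[x_k,x_{k+1}]$. By~\eqref{eq:dY} and Lemma~\ref{lem:angle},
\[
\partial_y\Im\big(e^{\pm\ii\pi/6}Y_k\big)
=\frac t3\cosh(u_k)\cos(\theta_k\pm\pi/6)>0.
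\]
As $R_k$ is in position, the function with the upper sign vanishes at $y=0$,
and the other vanishes at $y=\pi$. So the curve $y\mapsto X(x+\ii y)$ is
injective and avoids $p_k$. It lies in the sector spanned by $\Delta$ at
$p_k$, and touches the boundary of this sector only at its endpoints.

For $x=x_k$ the curve lies in the sectors at both $p_{k-1}$ and $p_k$, hence
in $\Delta$. By Schwarz reflection, six copies of $f(R_k)$ form a minimal
annulus around $\{p_k\}\times\R$. Its boundary projects into the convex
hexagon formed by the six copies of $\Delta$ at $p_k$. By the maximum
principle, its interior projects into the open hexagon.

It follows that $f$ is a proper injection of $S$ into $\Delta\times\R$. Only
$\partial S$ is mapped to the faces, and only the $z_k$ are mapped to the
edges. So the mirror images of $f(S)$ meet only where they are glued, and
their union is smooth across the faces. Near $z_k$ we use the coordinate
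$v=(z-z_k)^{1/3}$. Either $g$ or $1/g$ is $v^2$ times a holomorphic function
without zeros, and $dh=tv^2dv$. So $f$ extends from a sector of angle $\pi/3$
to an immersion of a disk. By Schwarz reflection, this disk is the union of
the six copies that meet at $f(z_k)$. Thus $M_t$ is smooth and properly
embedded.

Put $h_k=tc_k/3$. The section at height $h_k$ is a smooth simple closed curve
around $p_k$. It lies in the open hexagon, which embeds in $T$. The part of
$M_t$ between $h_{k-1}$ and $h_k$ consists of six copies of the pentagon
$\{c_{k-1}\le x\le c_k\}$, whose fifth vertex is $z_k$. It is connected and
two-sided, and has two boundary curves. It has $13$ vertices, $21$ edges and
$6$ faces, so its Euler characteristic is $-2$. Hence it is a torus minus two
disks.
\end{proof}

\subsection{The catenoid limit}

As $t\to0$, we have $m_k=-\log t+O(1)$ uniformly in $k$. On any region
$|x-c_k|\le L$, the products in~\eqref{eq:gk} tend to $1$. A curve
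$y\mapsto Y_k(x+\ii y)$ is determined by its derivative, because its endpoints
lie on two given transversal lines. So~\eqref{eq:dY} gives
\[
t^{-1}Y_k\to\cosh\Big(\frac{x-c_k}3\Big)e^{\ii(y/3-\pi/6)},
\qquad\text{while}\qquad t^{-1}(x_3-h_k)=\frac{x-c_k}3.
\]
Thus the rescaled $k$-th neck converges to a catenoid with axis
$\{p_k\}\times\R$.

Formula~\eqref{eq:gk} also gives $|u_k|\ge|x-c_k|/3-C$ on $R_k$, with an
absolute constant $C$. Hence, outside any fixed neighborhood of the three
vertical lines through the vertices of $\Delta$, the tangent planes of $M_t$
become uniformly horizontal. There is a sheet through each height $tx_k/3$,
and consecutive ones of these heights differ by $t(m_k+m_{k+1})\to0$. So $M_t$
converges to the horizontal foliation, and Theorem~\ref{thm:global} is proved.

\section{Convergence to TPMSs}\label{sec:asymptotic}

Fix $t<t_*$. Objects that belong to $\bm q'$ carry a prime, and $C$ denotes
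constants that do not depend on $k$.

\begin{proposition}\label{prop:decay}
If $q_k'=q_k$ for all large $k$, there is $\delta>1$ such that
$|m_k-m_k'|\le C\delta^{-k}$.
\end{proposition}

\begin{proof}
Let $\bm d=\bm m-\bm m'$, and let $J$ be the mean of $dP$ on the segment from
$\bm m'$ to $\bm m$. By~\eqref{eq:dominant}, we can choose
$\delta\in(1,1/\rho)$ so close to $1$ that
\[
J_{kk}-\sum_{j\ne k}\delta^{|j-k|}|J_{kj}|\ge\varphi'(\mu)/2
\quad\text{for all }k.
\]
Since $P(\bm m)=P'(\bm m')$, we have $J\bm d=P'(\bm m')-P(\bm m')$. For large
$k$, the arguments $\xi_n$ of $P_k'(\bm m')$ and $P_k(\bm m')$ differ only
when $n\le-k+C$. So $|(J\bm d)_k|\le C\delta^{-k}$ for all $k\in\Z$.

Fix $l$, and choose $k$ to maximize $\delta^{-|k-l|}|d_k|$. Then
$|d_j|\le\delta^{|j-k|}|d_k|$ for all $j$, so
$\frac12\varphi'(\mu)|d_k|\le|(J\bm d)_k|$. Hence
$|d_l|\le\delta^{-|k-l|}|d_k|\le C\delta^{-|k-l|-k}\le C\delta^{-l}$.
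\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}]
If $\bm q$ has period $N$, then so has $\bm m$ by uniqueness, while $(p_k)$
and $(s_k)$ have period $6N$. So $M_t$ is invariant under a vertical
translation. Conversely, a non-horizontal translation preserving $M_t$ shifts
the points $f(z_k)$, since they are the only points of $M_t$ with horizontal
tangent plane. It therefore shifts the necks and their axes, and $\bm q$ is
periodic.

Now suppose that $q_k'=q_k$ for large $k$. For such $k$ we have
$p_k'=\mathcal R(p_k)$, where $\mathcal R$ is a fixed rotational symmetry of
$\Delta$. The surface $\mathcal R(M_t)$ is a horizontal translate of $M_t$,
because $M_t$ is invariant under the rotation by the same angle about a vertex
of $\Delta$.

Identify $R_k$ and $R_k'$ affinely with the unit square. By
Proposition~\ref{prop:decay}, $x_k'-x_k$ converges. So the heights of
corresponding points differ by a constant plus $o(1)$. The value of $g_k$ in
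the Riemann sphere is a continuous function of the point of the square and of
the shifted sequence
\[
(m_{k+j},s_{k+j})_{j\in\Z}\in\big([\mu,\mu+1]\times\{\pm1\}\big)^\Z,
\]
which ranges in a compact space. The same holds for $Y_k$ by dominated
convergence, since $Y_k$ is determined by $\partial_yY_k$ and
$|\partial_yY_k|\le C(y(\pi-y))^{-2/3}$. Uniform continuity and
Proposition~\ref{prop:decay} show that $(Y_k',g_k')$ and $(Y_k,g_k)$ become
uniformly close as $k\to+\infty$. So $M_t'$ is asymptotic to a vertical
translate of $\mathcal R(M_t)$. The proof for $k\to-\infty$ is the same.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:twin}]
Let $2\pi t<2\pi t_*$ be the flux of the given rPD surface. Take
$\varepsilon_k=1$ for $k\ge1$ and $\varepsilon_k=-1$ for $k\le0$. By
Theorem~\ref{thm:asymptotic}, $M_t$ is not a TPMS, and after a translation it
is asymptotic to the given surface as $x_3\to+\infty$.

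We have $\varepsilon_{1-k}=-\varepsilon_k$, and $\Phi$ is unchanged when
$(\xi_n)$ is replaced by $(\xi_{-n})$. So $(m_{1-k})$ also
solves~\eqref{eq:period}, and $m_{1-k}=m_k$ by uniqueness. Hence
$x_{1-k}=-x_k$ and $s_{1-k}=s_k$. Pairing the factors $j$ and $1-j$
in~\eqref{eq:gk} gives $|g_0|=1$ on $x=0$. So $M_t$ meets the plane $x_3=0$
orthogonally, and is symmetric in it by Schwarz reflection.
\end{proof}

\section{Degenerate points of the Hecke form}\label{sec:hecke}

This section proves Proposition~\ref{prop:unfold}. The torus is arbitrary.

\subsection{The number of degenerate solutions}

As in~\cite{BE,CT}, the solutions of $G=C_0$ are the fixed points of the
anti-meromorphic map
\[
F(z)=z-\frac1b\,\overline{\big(G(z)-C_0\big)}
=-\frac1b\,\overline{\big(\zeta(z)+az-C_0\big)}.
\]
This map commutes with $\Lambda$. Its critical points solve $\wp=a$, so it has
at most two critical values modulo $\Lambda$. A solution is degenerate exactly
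when $|\bar\partial F|=1$ there.

\begin{lemma}\label{lem:two}
The equation $G=C_0$ has finitely many solutions in $T$, and at most two of
them are degenerate.
\end{lemma}

\begin{proof}
The iterate $F^2$ is meromorphic on $\C\setminus\Lambda$. It is not the
identity, because $F$ has more than one pole and so is not injective. Hence
the solutions are isolated. They do not accumulate at the pole of $G$, so they
are finite in number.

Let $D\subset\C$ be a bounded simply connected domain without critical values.
Outside small disjoint disks around the lattice points, $F(z)-z$ is bounded.
So $F^{-1}(D)$ lies in the union of these disks and one large disk, and each
of its components is bounded. Thus $F$ maps each component properly, hence
homeomorphically, onto $D$.

Let $\wt q\in\C$ be a degenerate solution. Then $F^2$ has multiplier $1$ at
$\wt q$. By the Leau--Fatou theory~\cite[\S10]{milnor}, there is a bounded
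domain $D_0$ near $\wt q$ with $F^2(D_0)\subset D_0$, in which all orbits
converge to $\wt q$, and a conformal map $\chi$ of $D_0$ onto $\{\Re z>0\}$
with $\chi\circ F^2=\chi+1$.

Suppose that no critical value has an orbit converging to $\wt q$. Let $D_1$
be the component of $F^{-1}(D_0)$ containing $F(D_0)$. For $n\ge1$, let
$D_{n+1}$ be the component of $F^{-1}(D_n)$ containing $D_{n-1}$. None of
these domains contains a critical value. By induction they are bounded and
simply connected, and $F\colon D_{n+1}\to D_n$ is a homeomorphism. The
conformal maps
\[
\chi\circ F^{2n}-n\colon D_{2n}\to\{\Re z>-n\}
\]
extend one another. So $\bigcup D_{2n}\subset\C\setminus\Lambda$ is
conformally equivalent to $\C$. This is impossible, since an injective entire
function is surjective.

So every degenerate solution attracts a critical value, and there are at most
two of those modulo $\Lambda$.
\end{proof}

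\subsection{Simultaneous unfolding}

A degenerate solution may disappear when $C_0$ is perturbed. The next lemma
says that it survives in a \emph{closed} half-plane of directions.

\begin{lemma}\label{lem:half}
Let $\wt q$ be a degenerate solution of $G=C_0$. There is a closed half-plane
$\Pi$, with $C_0$ on its boundary, that has the following property. For every
neighborhood $U$ of $\wt q$, all points of $\Pi\setminus\{C_0\}$ close enough
to $C_0$ are interior points of $G(U)$.
\end{lemma}

\begin{proof}
Choose $\psi\in\R$ with $e^{2\ii\psi}(a-\wp(\wt q))=b$. For $z=x+\ii y$,
formula~\eqref{eq:hecke} gives
\[
H(z):=\frac{e^{\ii\psi}}{2b}\big(G(\wt q+e^{\ii\psi}z)-C_0\big)=x+\eta(z),
\]
where $\eta$ is holomorphic and $\eta(z)=O(z^2)$. Since $0$ is an isolated
zero of $H$, we have $\eta(z)=cz^n+\cdots$ with $c\ne0$ and $n\ge2$. The
functions $X=\Re H=x+O(|z|^2)$ and $y$ are local coordinates, and in them
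\[
H=X+\ii R(X,y),\qquad R(X,y)=\Im\big(c(X+\ii y)^n\big)+O(|X+\ii y|^{n+1}).
\]
Again because the zero is isolated, $R(0,y)$ has a constant sign
$\sigma=\pm1$ for small $y>0$.

As $\lambda$ ranges over $\R$, the argument of $(1+\ii\lambda)^n$ sweeps an
open interval of length $n\pi\ge2\pi$. So there are $\lambda_1,\lambda_2$ for
which the numbers $\Im(c(1+\ii\lambda_j)^n)$ have opposite signs. Then
$R(X,\lambda_1X)$ and $R(X,\lambda_2X)$ have opposite signs for all small
$X\ne0$.

Take a small square $|X|,|y|\le\delta$ corresponding to a subset of $U$. By
the intermediate value theorem, its image under $H$ contains the open set
\[
\Big\{X+\ii Y:\ |X|<\delta,\ \min_{|y|\le\delta}R(X,y)<Y<
\max_{|y|\le\delta}R(X,y)\Big\}.
\]
For small $X$, the value $\sigma R(X,\delta)$ exceeds a positive constant.
Moreover $\min_y\sigma R(X,y)$ is negative if $X\ne0$, and is at most $0$ if
$X=0$. So the open set contains every sufficiently small $X+\ii Y\ne0$ with
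$\sigma Y\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unfold}]
Let $U_i$ be arbitrary neighborhoods of the solutions $\wt q_i$. If $\wt q_i$
is not degenerate, $G(U_i)$ is a neighborhood of $C_0$. By
Lemma~\ref{lem:two}, at most two solutions are degenerate, and two closed
half-planes with $C_0$ on their boundaries share a ray from $C_0$. So by
Lemma~\ref{lem:half}, $\bigcap_iG(U_i)$ has non-empty interior. By Sard's
theorem it contains a regular value of $G$.

This shows that $(\wt q_1,\dots,\wt q_n)$ lies in the closure of the
semianalytic set
\[
Z=\Big\{(v_1,\dots,v_n):\ G(v_1)=\dots=G(v_n),\ \prod_i\det dG(v_i)\ne0\Big\}.
\]
By the curve selection lemma~\cite{loj}, every point in the closure of a
semianalytic set is the value at $s=0$ of a real analytic path that lies in
the set for $s>0$. This path is the required $(\wt q_1(s),\dots,\wt q_n(s))$.
\end{proof}

\section{The period function}\label{sec:period}

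\subsection{Preliminaries}

For $\lambda>-1/2$ and $n\in\Z$, the classical beta integral gives
\begin{equation}\label{eq:moments}
\av{|1-w|^{2\lambda}w^n}=\frac{\Gamma(1+2\lambda)}{\Gamma(1+\lambda)^2}
\prod_{j=1}^{|n|}\frac{j-1-\lambda}{j+\lambda}.
\end{equation}
Thus $\gamma_-=\Gamma(1/3)/\Gamma(2/3)^2$ and
$\gamma_+=\Gamma(5/3)/\Gamma(4/3)^2$, and
\[
\av{w^{\pm1}}_-=\tfrac12,\quad\av{w^{\pm2}}_-=\tfrac25,\qquad
\av{w^{\pm1}}_+=-\tfrac14,\quad\av{w^{\pm2}}_+=-\tfrac1{14}.
\]
The moments decrease in absolute value as $|n|$ grows. So for a Fourier series
$F=\sum F_nw^n$, with the submultiplicative norm $\|F\|=\sum|F_n|$, we have
\begin{equation}\label{eq:wiener}
|\av{F}_-|\le\frac{\|F\|+|F_0|}2,\qquad|\av{F}_+|\le\frac{\|F\|+3|F_0|}4.
\end{equation}

\subsection{Monotonicity}

\begin{proof}[Proof of Proposition~\ref{prop:estimates}]
Put $B_n=w_n/(1-(-1)^n\xi_nw_n)$. Then $\partial_nA=\frac23AB_n$ and
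$\partial_nB_n=(-1)^nB_n^2$, so
\begin{align*}
\partial_l\alpha&=\tfrac23\av{AB_l}_-,&
\partial_l\partial_n\alpha&=\big(\tfrac49+\tfrac23(-1)^l\delta_{ln}\big)
\av{AB_lB_n}_-,\\
\partial_l\beta&=-\tfrac23\av{A^{-1}B_l}_+,&
\partial_l\partial_n\beta&=\big(\tfrac49-\tfrac23(-1)^l\delta_{ln}\big)
\av{A^{-1}B_lB_n}_+.
\end{align*}
Each of $A^{\pm1}$ is the product of a power series in $w$ and a power series
in $\bar w$. Both series have constant term $1$, and norm at most
\[
\prod_{n\ge1}(1-9^{-n})^{-2/3}\le(8/7)^{2/3}<1.094.
\]
The series $B_n/w_n$ has constant term $1$ and norm at most $9/8$. Since
$1.094^2<1.2$, we obtain
\begin{equation}\label{eq:norms}
\|A^{\pm1}-1\|\le0.2,\qquad\|A^{\pm1}B_l-w_l\|\le0.35,\qquad
\|A^{\pm1}B_lB_n-w_lw_n\|\le0.52.
\end{equation}

The constant Fourier coefficient of $A^{\pm1}B_l$ is at most $0.1$ in absolute
value, and so is that of $A^{\pm1}B_lB_n$ when $ln>0$. Indeed, for $l>0$ each
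of these functions is a product $U(w)V(\bar w)$ of power series with $U(0)=0$
and $\|V-1\|<0.1$. The leading coefficient of $U$ is $1$ and $\|U\|<2$, so no
coefficient of $U$ exceeds $1$ in absolute value. The case $l<0$ is symmetric.

Now~\eqref{eq:wiener} and~\eqref{eq:norms} give
\[
\av{AB_l}_-\ge\tfrac12-0.225=0.275,\qquad
-\av{A^{-1}B_l}_+\ge\tfrac14-0.1625=0.0875.
\]
Together with~\eqref{eq:norms}, this proves (a). If $ln>0$, we get in the same
way
\[
0<\av{AB_lB_n}_-\le0.71,\qquad
|\av{A^{-1}B_lB_n}_+|\le\tfrac1{14}+0.205<0.28.
\]
If $ln<0$, then $w_lw_n=1$, and both means are positive by~\eqref{eq:norms}.

To prove (b), put $\sigma_n=3\xi_n+(6|n|-3)\rho^{|n|}$. Then
$0\le\sigma_n\le6|n|9^{-|n|}\le2/3$, and the sum of the $\sigma_n$ over all
$n$ of one sign is at most $27/32$. The left side of (b) is
\[
E(m,\xi)=\gamma_-e^m\,\hat\alpha(\xi)-\gamma_+e^{-m}\hat\beta(\xi),\qquad
\hat\alpha=\alpha-\sum\sigma_n\partial_n\alpha,\quad
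\hat\beta=\beta+\sum\sigma_n\partial_n\beta.
\]
Keeping only the terms that may be negative, we find on $Q_\mu$
\begin{align*}
-\partial_l\hat\alpha&=2\partial_l\alpha+\sum_n\sigma_n\partial_l\partial_n\alpha
\ge\tfrac43\cdot0.275-\tfrac23\cdot\tfrac29\cdot0.71>0,\\
\partial_l\hat\beta&=4\partial_l\beta+\sum_n\sigma_n\partial_l\partial_n\beta
\ge\tfrac83\cdot0.0875
-0.28\big(\tfrac49\cdot\tfrac{27}{32}+\tfrac23\cdot\tfrac23\big)
>0.233-0.230>0.
\end{align*}
So $E$ decreases in every $\xi_l$, and $E(m,\xi)\ge E(m,\xi^\mu)$. At
$\xi=\xi^\mu$ we have $\sigma_n=6|n|\rho^{|n|}$, hence
\begin{equation}\label{eq:Ephi}
E(\mu,\xi^\mu)=\varphi'(\mu).
\end{equation}
If this is positive, then $\hat\alpha(\xi^\mu)>0$ because $\hat\beta>0$. So
$E(m,\xi^\mu)$ increases with $m$, and (b) follows.
\end{proof}

\subsection{The flux of the rPD surfaces}

\begin{proof}[Proof of Proposition~\ref{prop:rPD}]
We use standard formulas for elliptic functions
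from~\cite[Chapters~21--22]{WW}. Let $\vartheta_j$ be the theta functions with
nome $\rho$. Let $\kappa,\kappa'$ be the corresponding moduli and $K,K'$ the
complete integrals, so that $\mu=\pi K'/(6K)$. Put $r^3=\kappa/\kappa'$, which
increases from $0$ to $\infty$ with $\rho$.

\smallskip
\emph{Step 1: identification of the surface.}
The given data satisfy~\eqref{eq:period}. Let $h(y)$ be the
function~\eqref{eq:onsegment} for $k=0$. By the product formulas for theta
functions,
\[
W:=h^3=\frac{\vartheta_3(y/2)^2}{\vartheta_1(y/2)^2}
=\frac{\operatorname{ds}^2u}{\kappa\kappa'},\qquad u=\frac{Ky}\pi.
\]
So $W$ decreases from $\infty$ to $r^{-3}$ on $0<y\le\pi$, and
\begin{equation}\label{eq:W}
(dW/du)^2=4\kappa\kappa'\,W(W+r^3)(W-r^{-3}).
\end{equation}
After a rotation about the vertical axis, $g=-h$ on the segment $x=x_0$. There
$dz=\ii\,dy$, and substituting $W=-g^3$ in~\eqref{eq:W} gives~\eqref{eq:rPD}.

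We have $r^6=(\vartheta_2(0)/\vartheta_4(0))^4\ge16\rho$. So the D surface,
with $r^6=1/8$, has nome $\rho_D\le1/128$. The P surface has the complementary
modulus, so its nome is $\exp(\pi^2/\log\rho_D)>0.13>1/9$.

\smallskip
\emph{Step 2: a differential equation.} We claim that
\begin{equation}\label{eq:ode}
\varphi''(\mu)=\vartheta_3(0)^8\,\varphi(\mu).
\end{equation}
Let $p=(r^{-3}-r^3)/2$. In $\varphi=\frac1\pi\int_0^\pi(h+h^{-1})\,dy$,
substitute $(W-W^{-1})/2=p+v$. By~\eqref{eq:W} we get
$\varphi=(N_{1/3}+N_{-1/3})/N_0$ and $N_0^2=8\kappa\kappa'K^2$, where
\[
N_\lambda(p)=\int_0^\infty f_\lambda(p+v)\frac{dv}{\sqrt v},\qquad
f_\lambda(x)=\frac{e^{\lambda\operatorname{arsinh}x}}{\sqrt{1+x^2}}.
\]
The function $f=f_\lambda$ satisfies $(1+x^2)f''+3xf'+(1-\lambda^2)f=0$. It
follows that, for $|\lambda|<1/2$,
\[
\big((1+p^2)N_\lambda'\big)'+\big(\tfrac14-\lambda^2\big)N_\lambda
=-\int_0^\infty\frac{\partial}{\partial v}
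\Big[\sqrt v\,\big((2p+v)f'(p+v)+\tfrac32f(p+v)\big)\Big]dv=0.
\]
Let $\mathcal D=(1+p^2)N_0^2\,d/dp$ and $N=N_{1/3}+N_{-1/3}$. Then
$\mathcal D\varphi=(1+p^2)(N'N_0-NN_0')$, whose derivative in $p$ is $NN_0/9$.
Since $1+p^2=(2\kappa\kappa')^{-2}$, this gives
\[
\mathcal D^2\varphi=\tfrac19(1+p^2)N_0^4\,\varphi=\tfrac{16}9K^4\varphi.
\]
We have $dp/d\kappa=-1/(2\kappa^2\kappa'^3)$, and Legendre's relation gives
$d\mu/d\kappa=-\pi^2/(12\kappa\kappa'^2K^2)$. So
$\mathcal D=\frac{\pi^2}3\,d/d\mu$. As $\vartheta_3(0)^2=2K/\pi$, this
proves~\eqref{eq:ode}. Since $\varphi>0$, it is strictly convex.

\smallskip
\emph{Step 3: location of the minimum.}
At $\rho=1/128$ and $\xi=\xi^\mu$ we have $\sum\sigma_n=12\rho/(1-\rho)^2<0.1$
and $e^{2\mu}>5$. By~\eqref{eq:Ephi} and Proposition~\ref{prop:estimates}(a),
\[
e^\mu\varphi'(\mu)\ge5\cdot0.71\,\gamma_--1.29\,\gamma_+>0.
\]

The functions $\alpha(\xi^\mu)$ and $\beta(\xi^\mu)$ are holomorphic in
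$|\rho|<1$, so
\[
\varphi=\gamma_-\sum_{n\ge0}a_ne^{(1-6n)\mu}
+\gamma_+\sum_{n\ge0}b_ne^{-(1+6n)\mu},\qquad a_0=b_0=1.
\]
Write $\vartheta_3(0)^8=\sum e_j\rho^j=1+16\rho+112\rho^2+\cdots$, where all
$e_j\ge0$. Comparing coefficients in~\eqref{eq:ode} gives
\[
\big((6n-1)^2-1\big)a_n=\sum_{j=1}^ne_ja_{n-j},\qquad
\big((6n+1)^2-1\big)b_n=\sum_{j=1}^ne_jb_{n-j}.
\]
So all $a_n$ and $b_n$ are positive, and $a_1=\frac23$, $a_2=\frac{46}{45}$,
$b_1=\frac13$, $b_2=\frac{44}{63}$. The terms of $\varphi'$ with $n\ge3$ are
negative. Dropping them, we find at $\rho=1/9$
\[
e^\mu\varphi'(\mu)\le9^{1/3}\gamma_-\Big(1-\frac{10}{27}-\frac{506}{3645}\Big)
-\gamma_+\Big(1+\frac7{27}+\frac{572}{5103}\Big)<1.50-1.55<0.
\]
Hence $\varphi'$ vanishes at a point with $1/128<\rho<1/9$.
\end{proof}

\end{document}
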